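\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,enumitem,parskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\mc}{\mathcal}
\newcommand{\Cs}{\mathrm{C}^*}
\newcommand{\Uf}{U_{\mathrm{fin}}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\begin{document}

\begin{center}
\textbf{Separable C*-algebras as corners of group C*-algebras}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We show that every separable real or complex C*-algebra is a hereditary subalgebra of the universal C*-algebra of a finitely generated group with property (T), and is a corner if it is unital.
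The construction is effective, and it gives a single hyperbolic group $\Lambda$ such that a presentation of a C*-algebra is c.e.\ exactly when it embeds computably into $\Cs(\Lambda)$.
It follows that $\Cs(\Lambda)$ has no computable presentation, and is not contained in any C*-algebra which has one.
\end{abstract}

\section{Introduction}

In 1961, Higman~\cite{Hig} identified the finitely generated subgroups of finitely presented groups as the recursively presented ones, and deduced that one finitely presented group contains them all.
Two decades later, Rips~\cite{Rips} showed how to move the resulting pathologies into hyperbolic groups.
The algorithmic study of the universal (or full) group C*-algebra $\Cs(G)$ was begun by Fritz, Netzer, and Thom~\cite{FNT}.
Fox~\cite{Fox} then carried recursive presentations and word problems over to arbitrary real and complex C*-algebras, with group C*-algebras as the link between the two subjects.
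That link produces special C*-algebras from groups.
Our goal is to show that it can be reversed: every presentation of a C*-algebra already occurs inside a group C*-algebra.

Our main result, Theorem~\ref{main}, says that every separable C*-algebra is a hereditary subalgebra of $\Cs(G)$ for a finitely generated group $G$ with property (T).
So, in the complex case, every separable C*-algebra is stably isomorphic to an ideal of a group C*-algebra, and its spectrum is an open subset of the unitary dual of a group.
The effective form, Theorem~\ref{higman}, says that one hyperbolic group $\Lambda$ suffices to contain all c.e.\ presentations, and that this characterizes them.
The difficulty is that the relations of a C*-algebra involve addition.
Relations in a group are preserved by tensor products of representations, and linear relations are not.

The closest earlier results that we know of exhibit individual phenomena.
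A universal group C*-algebra need not be finite~\cite{Eck}, and need not embed into an ultrapower of a nuclear C*-algebra~\cite{OAI}.
Nishikawa~\cite{Nis} embeds every separable quasidiagonal C*-algebra into the reduced C*-algebra of an \'etale groupoid.
On the effective side, Goldbring and Sinclair~\cite{GS} deduced from Lin's theorem $\mathrm{MIP}^{\mathrm{co}}=\mathrm{coRE}$~\cite{Lin} that the standard presentation of $\Cs(F_2\times F_2)$ is not computable.
Goldbring~\cite{Gol} found a finitely presented group with solvable word problem whose reduced norm is not computable.
These last two results concern the standard presentation, and Fox showed that a finitely generated C*-algebra can have essentially different presentations.
For $\Cs(\Lambda)$ we rule out every computable presentation, and we use no quantum complexity theory.

In Section~\ref{sec3}, we construct a Kazhdan group which acts by infinite matrices over any given countable *-algebra, with image containing all finitary unitary matrices.
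The group comes from removing chambers from a building, as in the work of Barr\'e and Pichot~\cite{BP}.
The way it acts was suggested by the wreath-like products of Chifan, Ioana, Osin, and Sun~\cite{CIOS}.
In Section~\ref{sec4}, we study the vectors fixed by this group and show that a spectral gap separates those on which the matrices act linearly.
Here we adapt the multiplicativity argument of Olshanski~\cite{Ols}, and prove a finite substitute for Schoenberg's theorem on positive definite functions on spheres~\cite{Sch}; compare also Arveson~\cite{Arv}.
In Section~\ref{sec5}, we draw the consequences for c.e.\ presentations, and settle the two questions on word problems in~\cite{Fox}.

\section{Preliminaries}
\subsection{C*-algebras}

We write $\K$ for $\mathbb{R}$ or $\mathbb{C}$, and $\K_0$ for $\Q$ or $\Q(i)$ accordingly.
All C*-algebras and Hilbert spaces are over $\K$.
We write $\tilde A$ for $A$ with a new unit adjoined, whether or not $A$ is unital.
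A \textbf{corner} of $B$ is a subalgebra $zBz$, where $z\in B$ is a projection.
Embeddings are not required to be unital.

A \textbf{Kazhdan group} is a countable group with property (T); our reference is~\cite{BHV}.

\begin{fact}[\cite{AW,BHV}]\label{kazhdan}
Let $\Gamma$ be a Kazhdan group, let $S$ be a finite symmetric generating set containing $1$, and let $m=|S|^{-1}\sum_{s\in S}s$.
There are $\varepsilon>0$ and a projection $p_\Gamma\in\Cs(\Gamma)$ such that $\norm{m^n-p_\Gamma}\le(1-\varepsilon)^n$ for all $n\ge1$.
In every representation, $p_\Gamma$ is the projection onto the fixed vectors.
\end{fact}

\begin{fact}[\cite{BS,Zuk}]\label{zuk}
Suppose a group acts freely and cocompactly on a simply connected, locally finite, two-dimensional simplicial complex.
If every vertex link is connected and its normalized Laplacian has smallest positive eigenvalue greater than $1/2$, then the group is Kazhdan.
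\end{fact}

\begin{definition}
Let $R$ be a unital *-algebra over $\K_0$.
An element $r$ is \textbf{bounded} if, for some positive integer $N$, the element $N^2-r^*r$ is a finite sum of elements $s^*s$.
We say $R$ is \textbf{bounded} if all of its elements are.
In that case $\Cs(R)$ denotes the completion of $R$ for the supremum of the seminorms given by its representations on Hilbert spaces.
\end{definition}

The bounded elements form a *-subalgebra.
This is standard, and follows from the identities
\begin{align*}
(r+s)^*(r+s)+(r-s)^*(r-s)&=2r^*r+2s^*s,\\
N^2s^*s-(rs)^*(rs)&=s^*(N^2-r^*r)s,\\
N^2(N^2-rr^*)&=(N^2-rr^*)^2+r(N^2-r^*r)r^*.
\end{align*}

\subsection{Computability}

We follow~\cite{Fox}.
A \textbf{presentation} $A^\dagger=(A,\overline a)$ is a C*-algebra with a generating sequence.
Its \textbf{rational points} are the *-polynomials in $\overline a$ over $\K_0$ with no constant term.
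It is \textbf{computable} if the norms of rational points are uniformly computable.
It is \textbf{c.e.}\ if it is the universal C*-algebra $\Cs\langle\overline x\mid\mc R\rangle$ of a c.e.\ set $\mc R$ of relations $\norm{r}\le d$.
Here $r$ is a rational point, $d$ is a positive dyadic rational, and $\mc R$ contains a bound for each generator.
Every presentation has this form if we do not ask that $\mc R$ be c.e.

\begin{fact}[{\cite[Theorem 3.3]{Fox}}]\label{rightce}
A presentation is c.e.\ if and only if the norms of its rational points are uniformly approximable from above.
\end{fact}

A point of $A^\dagger$ is \textbf{computable} if it can be effectively approximated by rational points.
A *-homomorphism between presentations is \textbf{computable} if the images of the rational points are uniformly computable.
We use these terms whether or not the presentations are computable.
For a finitely generated group $G$, the \textbf{standard presentation} of $\Cs(G)$ is given by a finite generating set of $G$.
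It is c.e.\ when $G$ is recursively presented.

A *-algebra over $\K_0$ is \textbf{c.e.}\ if it is given by c.e.\ sets of generators and polynomial equations.

\begin{lemma}\label{ring}
For every presentation $(A,\overline a)$ there are a countable bounded *-algebra $R$, elements $x_j\in R$, and an isomorphism $\Cs(R)\cong\tilde A$ which sends $x_j$ to $a_j$.
If the presentation is c.e., then $R$ can be taken c.e., with the $x_j$ among its generators.
\end{lemma}
\begin{proof}
Write the presentation as $\Cs\langle\overline x\mid\mc R\rangle$.
Let $R$ be generated by $\overline x$ and, for each relation $\norm r\le d$ in $\mc R$, by self-adjoint elements $y_1,y_2,\ldots$ subject to
\[y_1^2=d^2-r^*r,\qquad y_{k+1}^2=y_k.\]
The $x_j$ and the $y_1$ are bounded.
So are the other $y_k$, since $2y_{k+1}^2+(1-y_k)^2=1+y_k^2$.
In any representation each $y_k$ is positive, so $\norm r\le d$ and $y_k=(d^2-r^*r)^{2^{-k}}$.
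Conversely, this formula extends any representation of $(\overline x,\mc R)$ to $R$.
\end{proof}

\subsection{Linear algebra}

Let $R$ be a unital *-algebra and let $X$ be a set.
We write $R^{(X)}$ for the right $R$-module of finitely supported column vectors, with basis $(e_x)_{x\in X}$.
A family $(v_j)$ is \textbf{orthonormal} if $v_j^*v_k=\delta_{jk}1$, and $v$ is a \textbf{unit vector} if $v^*v=1$.

Let $U(X)$ be the group of unitary $X\times X$ matrices over $R$ with finitely many nonzero entries in each row and column.
Such a matrix is \textbf{finitary} if it agrees with the identity outside $F\times F$ for a finite set $F$, and the least such $F$ is its \textbf{support}.
The finitary matrices form a normal subgroup $\Uf(X)$.
For $F\subseteq X$, we regard $U(F)$ as a subgroup of $U(X)$.
We identify permutations with their matrices.

\begin{lemma}\label{linalg}
Let $X$ be infinite.
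\begin{enumerate}[label=(\alph*)]
\item $\Uf(X)$ is transitive on orthonormal families of any given finite length.
\item If $g\in U(X)$ and $F\subseteq X$ is finite, then $g$ agrees on $R^{(F)}$ with an element of $\Uf(X)$.
\item If a subgroup of $\Uf(X)$ contains all transpositions, and contains $\Uf(F)$ for an infinite $F\subseteq X$, then it is $\Uf(X)$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $(v_j)$ and $(w_j)$ are orthonormal and mutually orthogonal, then $1-\sum_j(v_j-w_j)(v_j-w_j)^*$ is a finitary unitary which exchanges them.
For (a), apply this twice, passing through basis vectors outside the supports of both families.
Part (b) follows from (a).
For (c), conjugate any finitary matrix into $\Uf(F)$ by a finitary permutation.
\end{proof}

\section{Finitary matrices and property (T)}\label{sec3}

Here we prove the following.

\begin{theorem}\label{cover}
There are a finitely presented Kazhdan group $\Gamma$ and a computable sequence $(\delta_n)$ in $\Gamma$, with normal closure $\Gamma_0$, which have the following property.
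For every countable unital *-algebra $R$ there are a countably infinite set $X$ and a homomorphism $\pi\colon\Gamma\to U(X)$ such that
\[\pi(\Gamma_0)=\Uf(X).\]
If $R$ is c.e., then the rows and columns of $\pi(\gamma)$ can be computed from $\gamma$, and the finitary matrix $\pi(\delta_n)$ can be computed from $n$.
\end{theorem}

\subsection{The group}

Let $\Delta$ be the Bruhat--Tits building of $\mathrm{SL}_3(\Q_{37})$.
It is a CAT(0) complex of equilateral triangles, called chambers, and each edge lies in $38$ chambers.
See~\cite{AB} for buildings and~\cite{BH} for CAT(0) geometry.
Let $Q$ be a torsion-free cocompact lattice in $\mathrm{SL}_3(\Q_{37})$, which exists by~\cite{BoH} and Selberg's lemma.
It acts on $\Delta$ freely and preserves types.

Choose five distinct triangles $\overline D_0,\ldots,\overline D_4$ of the finite complex $Q\backslash\Delta$, and let $Y$ be obtained by removing their interiors.
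Fix a vertex $y_0$ of $\overline D_0$ and a vertex $v_0\in\Delta$ over it.
Let $\Gamma=\pi_1(Y,y_0)$, with loops composed from right to left.
There is a surjection $\gamma\mapsto\overline\gamma$ from $\Gamma$ onto $Q$, where the lift of $\gamma$ starting at $v_0$ ends at $\overline\gamma^{\,-1}v_0$.
Its kernel is normally generated by loops around the five missing triangles.

\begin{lemma}
$\Gamma$ is a Kazhdan group.
\end{lemma}
\begin{proof}
A vertex link of $\Delta$ is the incidence graph of a projective plane of order $37$.
It is $38$-regular, and its combinatorial Laplacian has spectral gap $38-\sqrt{37}$.
A link in the universal cover of $Y$ is this graph with at most five edges removed.
Removing an edge lowers the gap by at most $2$.
So the link is connected, and its normalized gap is at least $(28-\sqrt{37})/38>1/2$.
Apply Fact~\ref{zuk}.
\end{proof}

\subsection{Slits}

We will define $\pi$ by cutting copies of $\Delta$ along branching rays and regluing them with matrices.

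\begin{definition}
Let $D$ be a chamber and let $s_1s_2\cdots$ be an infinite reduced word in the affine Weyl group.
A chamber has \textbf{level} $n$ if it is the end of a gallery of type $s_1\cdots s_n$ starting at $D$.
The set $\Sigma$ of all such chambers, for $n\ge0$, is a \textbf{slit} with \textbf{base} $D$.
The edge of type $s_{n+1}$ of a chamber of level $n$ is said to be \textbf{cut} by $\Sigma$.
\end{definition}

A gallery of reduced type is minimal, and is determined by its type and its ends.
Hence a cut edge lies in one chamber of some level $n$ and in $37$ chambers of level $n+1$.
The base has exactly one cut edge, every other chamber of $\Sigma$ has exactly two, and a chamber outside $\Sigma$ has none.
By induction on the level, there is therefore an antisymmetric function $w$ on oriented edges such that
\begin{itemize}
\item $w=\pm1$ on the cut edges, and $w=0$ on all others;
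\item the sum of $w$ around a chamber is $0$, except around $D$, where it is $\pm1$.
\end{itemize}

\begin{lemma}\label{paths}
Given finitely many pairwise disjoint slits, any two vertices of $\Delta$ are joined by a path with no cut edge.
\end{lemma}
\begin{proof}
It is enough to join the ends of each cut edge, and we induct on the level.
By disjointness, an edge of a chamber in one slit is not cut by another slit.
The ends of the cut edge of a base are joined by its other two edges.
In any other chamber of a slit, the two cut edges share a vertex, and their other ends are joined by the third edge.
\end{proof}

Let $\overline\Delta=\Delta\cup\partial\Delta$ have the cone topology.
This is a Hausdorff space on which $Q$ acts by homeomorphisms.

\begin{lemma}\label{small}
Let $\mc O\subseteq\overline\Delta$ be a neighborhood of a point $\eta\in\partial\Delta$, and let $\overline D$ be a triangle of $Q\backslash\Delta$.
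There is a slit, with a computable word and with base over $\overline D$, whose chambers all lie in $\mc O$.
\end{lemma}
\begin{proof}
Let $o$ be the barycenter of a chamber $C$.
By cocompactness, there are chambers $D$ over $\overline D$ within a fixed distance of points arbitrarily far along the ray from $o$ to $\eta$.
Take an apartment containing $C$ and $D$.
In it, take a ray from $o$ through an interior point $c$ of $D$, whose slope in lattice coordinates is algebraic and irrational.
This ray misses all vertices and crosses each wall at most once.
So the types of the edges it crosses form a computable infinite reduced word.
Let $s_1s_2\cdots$ be the part of the word after $c$, and let $\Sigma$ be the corresponding slit with base $D$.

Follow the ray from $C$ to $D$, and then follow any gallery of type $s_1\cdots s_n$.
The resulting gallery has reduced type, so it lies in an apartment.
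In that apartment it follows a straight line from $o$ through $c$.
Thus every chamber of $\Sigma$ contains a point $x$ with $c\in[o,x]$.
By convexity of the metric, all of these chambers lie in $\mc O$ once $D$ is far enough out.
\end{proof}

We now fix five slits.
Let $S$ be a finite generating set of $Q$ containing $1$.
Choose distinct $\eta_1,\ldots,\eta_4\in\partial\Delta$, and choose $\eta_0\in\partial\Delta$ so that no $a\eta_0$ with $a\in S$ is among them.
Choose neighborhoods $\mc O_j$ of the $\eta_j$ so that $\mc O_1,\ldots,\mc O_4$ are disjoint from each other and from every $a\mc O_0$.

For $1\le j\le4$, let $\Sigma_j$ be a slit in $\mc O_j$ with base $D_j$ over $\overline D_j$.
By Lemma~\ref{paths}, there is a path $P_j$ from $v_0$ to a vertex of $D_j$ with no edge cut by $\Sigma_1,\ldots,\Sigma_4$.
Shrink $\mc O_0$ so that every $a\mc O_0$ also misses these four paths.
Finally, let $\Sigma_0$ be a slit in $\mc O_0$ with base $D_0$ over $\overline D_0$.
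We write $w_j$ for the function associated to $\Sigma_j$.

\subsection{The matrices}

Let $I=\Z^2\times\N$, and call each set $\{(m,n)\}\times\N$ a \textbf{cell}.
Enumerate $\Uf(\N)$ as $u_0,u_1,\ldots$.
Following the commutator trick of B.~H.~Neumann and H.~Neumann~\cite{NN}, define $b_1,\ldots,b_4\in U(I)$ as follows:
\begin{itemize}
\item $b_1$ shifts every cell $(m,n)$ to $(m,n+1)$;
\item $b_2$ shifts every cell $(m,0)$ to $(m+1,0)$, and fixes the other cells;
\item $b_3$ acts on the cell $(m,n)$ by $u_n$ if $m,n\ge0$, and fixes the other cells;
\item $b_4$ is the transposition of $(0,0,0)$ and $(0,1,0)$.
\end{itemize}

\begin{lemma}\label{fiber}
The normal closure in $\langle b_1,\ldots,b_4\rangle$ of $b_4$ and the commutators $[b_1^{-n}b_3b_1^n,b_2]$, for $n\ge0$, is $\Uf(I)$.
\end{lemma}
\begin{proof}
With the convention $[g,h]=ghg^{-1}h^{-1}$, the $n$-th commutator acts by $u_n$ on the cell $(0,0)$ and trivially elsewhere.
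Conjugating by $b_1$ and $b_2$ gives every finitary unitary on every cell.
The conjugate of $b_4$ by $b_1^nb_2^m$ links the cells $(m,n)$ and $(0,n+1)$.
So we obtain all transpositions, and Lemma~\ref{linalg}(c) applies.
\end{proof}

We think of $\Delta\times I$ as a family of \textbf{sheets} indexed by $I$.
For $0\le j\le4$ we specify a set $I_j\subseteq I$, elements $a_{j,i}\in Q$ for $i\in I_j$, and a matrix $b_j\in U(I_j)$.
\begin{itemize}
\item For $j\ge1$, let $I_j=I$, let $a_{j,i}=1$, and let $b_j$ be as above.
\item For $j=0$, choose distinct indices $i_a\in I$ for $a\in S$.
Let $I_0=\{i_a: a\in S\}$, let $a_{0,i_a}=a$, and let $b_0$ permute $I_0$ in a single cycle.
\end{itemize}
For $i\in I_j$, we say the slit $a_{j,i}\Sigma_j$ \textbf{lies in sheet} $i$.
By our choices, the slits lying in any one sheet are pairwise disjoint.
For a vertex $v$ of $\Delta$, let
\[B_j(v)=\{(a_{j,i}v,i): i\in I_j\},\]
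which we identify with $I_j$.

For a vertex $y$ of $Y$, let $X_y$ be the set of pairs $(v,i)$ with $v$ over $y$ and $i\in I$.
For an oriented edge $\epsilon$ of $Y$ from $y$ to $y'$, define a unitary $T_\epsilon\colon R^{(X_y)}\to R^{(X_{y'})}$ by two rules.
\begin{enumerate}[label=(\roman*)]
\item If a lift $(v,v')$ of $\epsilon$ is cut by $\Sigma_j$, then $T_\epsilon$ maps $R^{(B_j(v))}$ to $R^{(B_j(v'))}$ by the matrix $b_j^{w_j(v,v')}$.
\item If a lift $(v,v')$ of $\epsilon$ is not cut by any slit lying in sheet $i$, then $T_\epsilon e_{(v,i)}=e_{(v',i)}$.
\end{enumerate}
An edge is cut by at most one slit in each sheet, so exactly one rule applies to each basis vector.
Reversing $\epsilon$ inverts $T_\epsilon$.

\begin{lemma}\label{holonomy}
The product of the $T_\epsilon$ around a triangle of $Y$ is the identity.
The product around $\overline D_j$, starting at the image of a vertex $v$ of $D_j$, acts by $b_j^{\pm1}$ on $R^{(B_j(v))}$ and fixes all other basis vectors.
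\end{lemma}
\begin{proof}
Consider a basis vector $e_{(v',i)}$, and lift the triangle to a chamber $C'$ at $v'$.
If $C'$ belongs to no slit in sheet $i$, then rule (ii) applies three times and the vector is fixed.

Otherwise $C'=a_{j,i}C$ and $v'=a_{j,i}v$ for some $j$, some $C\in\Sigma_j$, and some vertex $v$ of $C$.
For each $k\in I_j$, the chamber $a_{j,k}C$ belongs to $a_{j,k}\Sigma_j$, so no other slit in sheet $k$ cuts its edges.
Hence the whole of $R^{(B_j(v))}$ is carried back to itself, by $b_j$ raised to the sum of $w_j$ around $C$.
This sum is $0$ unless $C=D_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cover}]
Let $X=X_{y_0}$.
By Lemma~\ref{holonomy}, multiplying the $T_\epsilon$ along loops defines a homomorphism $\pi\colon\Gamma\to U(X)$.
Let $F=\{v_0\}\times I\subseteq X$.

Let $\gamma_0$ be the boundary loop of $\overline D_0$.
The vertex of $D_0$ over $y_0$ is $hv_0$ for some $h\in Q$.
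Then $\pi(\gamma_0)$ is a finitary permutation, which cyclically permutes the indices $(ahv_0,i_a)$ for $a\in S$.

For $j\ge1$, let $\gamma_j$ be the image of the loop which follows $P_j$, goes around $D_j$, and returns along $P_j$.
No edge of $P_j$ is cut in any sheet.
So, with the right orientation, $\pi(\gamma_j)$ is the matrix $b_j\in U(F)$.

Let $(\delta_n)$ list $\gamma_0$, $\gamma_4$, and the commutators $[\gamma_1^{-n}\gamma_3\gamma_1^n,\gamma_2]$.
Let $\mc N=\pi(\Gamma_0)$.
This is a normal subgroup of $\pi(\Gamma)$, and Lemma~\ref{fiber} gives
\[\Uf(F)\subseteq\mc N\subseteq\Uf(X).\]

Fix a basis vector $e$ with index in $F$.
We claim that every basis vector lies in $\mc Ne$.
The group $\Gamma$ acts on the set of $\mc N$-orbits in $\pi(\Gamma)e$.
The loop $\gamma_0$ acts trivially, since $\pi(\gamma_0)\in\mc N$.
So does each $\gamma_j$ with $j\ge1$, since by Lemma~\ref{linalg}(b) the matrix $b_j$ agrees on any given vector with an element of $\Uf(F)$.
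Therefore the action factors through $Q$.

Let $\mathbf c=\mc Ne$, which contains every $e_{(v_0,i)}$.
Given $g\in Q$ and $i\in I$, Lemma~\ref{paths} provides a path from $v_0$ to $gv_0$ with no edge cut in sheet $i$.
Its image is a loop $\gamma$ with $\overline\gamma=g^{-1}$ and $\pi(\gamma)e_{(v_0,i)}=e_{(gv_0,i)}$.
Hence $e_{(gv_0,i)}$ lies in the orbit $g^{-1}\mathbf c$.
Since $\pi(\gamma_0)\in\mc N$, we get $h^{-1}a^{-1}\mathbf c=h^{-1}\mathbf c$ for every $a\in S$.
So $Q$ fixes $\mathbf c$, and the claim follows.

Given $x\in X\setminus F$, write $e_x=\nu e$ with $\nu\in\mc N$, and choose $y\in F$ outside the support of $\nu$.
Then $\nu$ conjugates the transposition of $e$ and $e_y$ to the transposition of $e_x$ and $e_y$.
Thus $\mc N$ contains all transpositions, and $\mc N=\Uf(X)$ by Lemma~\ref{linalg}(c).

For the last statement, note that $Q$ has solvable word problem because it acts geometrically on a CAT(0) space.
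So $\Delta$ and the action of $Q$ are computable.
The functions $w_j$ are computable, since the words defining the slits are.
If $R$ is c.e., then so is the set of finite unitary matrices over $R$, and we take the enumeration $(u_n)$ to be computable.
The rows and columns of each $T_\epsilon$ are then computable, and the matrices $\pi(\delta_n)$ were given explicitly.
\end{proof}

\section{Corners of group C*-algebras}\label{sec4}

Fix a nonzero countable bounded *-algebra $R$, and let $\Gamma$, $X$, and $\pi$ be as in Theorem~\ref{cover}.
Adjoin a new index $0$ to $X$ to form $X_+$.
Let
\[\mc U=\Uf(X_+),\qquad \mc U_0=\Uf(X).\]
Then $\mc U_0$ is the stabilizer of $e_0$ in $\mc U$, and $\Gamma$ acts on $\mc U$ by conjugation through $\pi$.

\begin{definition}
Let $G$ be the quotient of $\mc U\rtimes\Gamma$ by the relations $\delta_n=\pi(\delta_n)$, where the right side is read in $\mc U$.
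\end{definition}

There is a homomorphism $G\to U(X_+)$ which is the inclusion on $\mc U$ and is $\pi$ on $\Gamma$.
So we may regard $\mc U$ as a subgroup of $G$.
The elements $\gamma\in\Gamma_0$ with $\gamma=\pi(\gamma)$ in $G$ form a normal subgroup of $\Gamma$ containing every $\delta_n$.
Hence the image $H$ of $\Gamma$ in $G$ contains $\mc U_0$.
Also $G=\mc UH$.

\begin{proposition}\label{group}
$G$ is a finitely generated Kazhdan group.
If $R$ is c.e., then $G$ is recursively presented.
\end{proposition}
\begin{proof}
Let $\sigma$ transpose $0$ with an index in $X$.
Any $g\in\mc U$ is conjugated into $\mc U_0$ by the transposition of $0$ with an index of $X$ outside its support.
That transposition lies in $\mc U_0\sigma\mc U_0$, so $G=H\sigma H\sigma H$.
In particular, $G$ is finitely generated.
In an affine isometric action of $G$ on a Hilbert space, $H$ fixes a point, and the $G$-orbit of that point is bounded.
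So $G$ has a fixed point, and it is Kazhdan by the Delorme--Guichardet theorem~\cite{BHV}.

If $R$ is c.e., then the finitary unitaries and their multiplication table can be enumerated.
By Theorem~\ref{cover}, so can the remaining relations of $G$.
A finitely generated group with a c.e.\ presentation on countably many generators is recursively presented.
\end{proof}

Let $p\in\Cs(G)$ be the image of $p_\Gamma$.
Thus $hp=ph=p$ for all $h\in H$.

\begin{lemma}\label{mult}
If the supports of $g,g'\in\mc U$ have no index of $X$ in common, then $pgpg'p=pgg'p$.
\end{lemma}
\begin{proof}
Fix a representation of $G$ and an $H$-fixed vector $\xi$.
Let $p_0$ be the projection onto the $\mc U_0$-fixed vectors.
It commutes with $H$, which normalizes $\mc U_0$.
Given $\gamma\in\Gamma$, Lemma~\ref{linalg}(b) provides $h\in\mc U_0$ with $\gamma g'\gamma^{-1}=hg'h^{-1}$.
Then
\[\gamma p_0g'\xi=p_0\gamma g'\gamma^{-1}\xi=p_0hg'h^{-1}\xi=p_0g'\xi.\]
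So $p_0g'\xi$ is $H$-fixed, and it equals $pg'\xi$.

Choose permutations $h_n\in\mc U_0$ which fix the support of $g$ pointwise, and which move the part of the support of $g'$ lying in $X$ to pairwise disjoint sets.
Each element of $\mc U_0$ commutes with $h_ng'h_n^{-1}$ for all large $n$.
Hence every weak limit point of $h_ng'\xi$ is $\mc U_0$-fixed.
As $p_0h_ng'\xi=p_0g'\xi$, the sequence converges weakly to $pg'\xi$.
Finally, $pgh_ng'\xi=pgg'\xi$ for every $n$, because $h_n$ commutes with $g$.
\end{proof}

Let $\xi$ be an $H$-fixed vector in a representation of $G$.
Every unit vector $v\in R^{(X_+)}$ is $ge_0$ for some $g\in\mc U$, and we define
\[\xi[v]=g\xi.\]
This is independent of the choice of $g$.
Moreover $g\xi[v]=\xi[gv]$ for every $g\in G$, where $G$ acts on $R^{(X_+)}$ through $U(X_+)$.

Let $\zeta=-1$ if $\K=\mathbb R$ and $\zeta=i$ if $\K=\mathbb C$.
Name three indices of $X$ as $1,2,3$.

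\begin{definition}
An $H$-fixed vector $\xi$ is \textbf{linear} if $\xi[\zeta e_0]=\zeta\xi$ and
\[\xi\big[\tfrac12(e_0+e_1+e_2+e_3)\big]=\tfrac12\big(\xi[e_0]+\xi[e_1]+\xi[e_2]+\xi[e_3]\big).\]
\end{definition}

\begin{proposition}\label{gap}
There is a projection $z\in\Cs(G)$ which, in every representation, projects onto the linear vectors.
It is a computable point of the standard presentation.
\end{proposition}
\begin{proof}
Let $O\subseteq\mc U$ be the group of finitary orthogonal matrices over $\Q$.
If $g,g'\in O$ satisfy $g_{00}=g'_{00}$, then an element of $O\cap\mc U_0$, either a reflection or the identity, sends $ge_0$ to $g'e_0$.
So $pgp=pg'p$.
We may therefore write $\theta_t=pgp$, where $g\in O$ and $t=g_{00}$.
These elements are self-adjoint.
Let $\theta=\theta_{1/2}$.
By Lemma~\ref{mult}, $\theta_{1/4}=\theta^2$.

Let $J\in\mc U$ multiply $e_0$ by $\zeta$ and fix the other basis vectors.
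It commutes with $H$, and so with $p$.
It also commutes with each $\theta_t$.
Indeed, multiplication by $\zeta$ on $0$ and on the support of $g$ commutes with $g$, and differs from $J$ by an element of $\mc U_0$.
Let
\[q=\tfrac14\sum_{k=0}^3\zeta^{-k}J^kp.\]
This is the projection onto the $H$-fixed vectors with $\xi[\zeta e_0]=\zeta\xi$.
On its range $\theta_1=1$ and $\theta_{-t}=-\theta_t$, so $\theta_0=0$.
For $\xi$ in this range and rational unit vectors $v,v'$, we have
\begin{equation}\label{kernel}
\langle\xi[v],\xi[v']\rangle=\langle\xi,\theta_{v\cdot v'}\xi\rangle.
\end{equation}
It follows that
\[\Big\lVert\xi\big[\tfrac12\textstyle\sum_{j=0}^3e_j\big]-\tfrac12\sum_{j=0}^3\xi[e_j]\Big\rVert^2=\langle\xi,(2-4\theta)\xi\rangle.\]
So $\theta\le1/2$ on the range of $q$, and the linear vectors form the eigenspace for $1/2$.
We show this eigenvalue is isolated.

Label sixteen indices by $\F_2^4$.
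Let $V$ be the additive group of polynomial functions $\F_2^4\to\F_2$ of degree at most $2$, which has order $2^{11}$.
For $f\in V$, put
\[v_f=\tfrac14\sum_y(-1)^{f(y)}e_y,\qquad\beta(f)=\tfrac1{16}\sum_y(-1)^{f(y)}.\]
Then $v_f$ is a unit vector and $v_f\cdot v_{f'}=\beta(f+f')$.
By the classification of quadratic forms over $\F_2$, the values of $\beta$ lie in $\{0,\pm\frac14,\pm\frac12,\pm1\}$.
The values $\pm1$ occur only at the two constant functions.

Let $\chi$ be a character of $V$ which is $-1$ on the constant function $1$.
By \eqref{kernel},
\[0\le\Big\lVert\sum_f\chi(f)\xi[v_f]\Big\rVert^2=2^{11}\langle\xi,P(\theta)\xi\rangle,\]
where
\[P(x)=2+c_1x+c_2x^2,\qquad c_k=\sum_{|\beta(f)|=2^{-k}}\chi(f)\operatorname{sgn}\beta(f).\]
Observe that
\[P(\tfrac12)=\sum_f\chi(f)\beta(f),\qquad P(\tfrac18)=\sum_f\chi(f)\beta(f)^3.\]
The functions $\beta$ and $\beta^3$ are linear combinations of the characters $f\mapsto\prod_{y\in E}(-1)^{f(y)}$ with $|E|\in\{1,3\}$.
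There are at most $16+560=576$ such characters, while there are $1024$ choices for $\chi$.
So we can choose $\chi$ with $P(\frac12)=P(\frac18)=0$, and then $P(x)=2(1-2x)(1-8x)$.

Since $P(\theta)\ge0$ on the range of $q$, the spectrum of $\theta$ there lies in $[-1,\frac18]\cup\{\frac12\}$.
Hence the elements $\big(\frac23(1+\theta)q\big)^n$ converge to the required projection $z$, with error at most $(3/4)^n$.
By Fact~\ref{kazhdan}, $p$ is computable, so $z$ is computable as well.
\end{proof}

The two identities defining a linear vector imply all other linear identities.

\begin{lemma}\label{linear}
If $\xi$ is linear, then $v\mapsto\xi[v]$ extends uniquely to a $\K_0$-linear, $G$-equivariant map $\Xi_\xi$ on $R^{(X_+)}$.
\end{lemma}
\begin{proof}
Since $R$ is bounded, every $r\in R$ is a rational multiple of an entry of a unit vector.
Averaging that vector with the one obtained by negating its other entries, we see that the unit vectors span $R^{(X_+)}$.
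It remains to show that each $\K_0$-linear relation among unit vectors $v_j$ also holds among the $\xi[v_j]$.

By equivariance and Lemma~\ref{linalg}(a), we have $\xi[\zeta v]=\zeta\xi[v]$ for every unit vector $v$, and the four-term identity holds for every orthonormal family of length four.
By induction, if $m=4^t$ and $v_1,\ldots,v_m$ are orthonormal, then
\begin{equation}\label{sum}
\xi\Big[2^{-t}\sum_j\pm v_j\Big]=2^{-t}\sum_j\pm\xi[v_j].
\end{equation}

Now take any linear relation among unit vectors.
Clear denominators, repeat terms, and absorb powers of $\zeta$ into the vectors, so that it reads $v_1+\cdots+v_m=0$.
By doubling it and adding pairs $v,-v$, we may assume $m=4^t$.
Let $E$ be a finite set which supports all the $v_j$.
Choose permutations $\iota_1=1,\iota_2,\ldots,\iota_m\in\mc U$ which move $E$ to pairwise disjoint sets.
Let $(h_{lj})$ be an $m\times m$ Hadamard matrix whose first row consists of ones, and put
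\[v_j'=2^{-t}\sum_lh_{lj}\iota_lv_j.\]
Then $(v_j')^*v_k'=4^{-t}\sum_lh_{lj}h_{lk}\,v_j^*v_k=\delta_{jk}1$.
So $v'=2^{-t}\sum_jv_j'$ is a unit vector, and two applications of \eqref{sum} give
\[\xi[v']=4^{-t}\sum_{l,j}h_{lj}\,\xi[\iota_lv_j].\]
Let $s\in\mc U$ be $-1$ on $E$ and $1$ elsewhere.
The part of $v'$ supported on $E$ is $4^{-t}\sum_jv_j=0$, so $s$ fixes $\xi[v']$.
On the right side, $s$ negates the terms with $l=1$ and fixes the others.
Therefore $\sum_j\xi[v_j]=0$.
\end{proof}

\begin{theorem}\label{corner}
There is an isomorphism $\rho\colon\Cs(R)\to z\Cs(G)z$ such that $\rho(g_{00})=zgz$ for all $g\in\mc U$.
\end{theorem}
\begin{proof}
Represent $\Cs(G)$ faithfully on $\mc H$.
For $r\in R$ and $\xi\in z\mc H$, define
\[\rho(r)\xi=\Xi_\xi(e_0r).\]
This is $\K_0$-linear in $r$.
By equivariance, $\eta=\rho(r)\xi$ is $H$-fixed, and $\eta[v]=\Xi_\xi(vr)$ for every unit vector $v$.
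Hence $\eta$ is linear, and $\Xi_\eta(v)=\Xi_\xi(vr)$ for all $v$.
Taking $v=e_0r'$ gives $\rho(r')\rho(r)=\rho(r'r)$.

For $g\in\mc U$, we have
\[g\xi=\Xi_\xi(ge_0)=\sum_x\Xi_\xi(e_xg_{x0}).\]
If $x\ne0$, the sign change at $x$ lies in $\mc U_0$ and negates the term indexed by $x$.
So $z$ annihilates that term, and $zg\xi=\rho(g_{00})\xi$.
Every element of $R$ is a rational multiple of some $g_{00}$.
Thus $\rho$ takes values in $z\Cs(G)z$, and it preserves adjoints because $(g^{-1})_{00}=g_{00}^*$.
So $\rho$ extends to a *-homomorphism on $\Cs(R)$.
It is surjective, since $G=\mc UH$ and $hz=z$ for $h\in H$.

To see that $\rho$ is isometric, take any representation of $R$ on a Hilbert space $L$.
Then $G$ acts by matrices on $\ell^2(X_+)\otimes L$.
The vectors in $e_0\otimes L$ are linear, and the compression of $g\in\mc U$ to this subspace is $g_{00}$.
So the compression of $\rho(r)$ to it is $r$.
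Hence $\norm{\rho(r)}$ is at least the norm of $r$ on $L$.
\end{proof}

\begin{theorem}\label{main}
Every separable C*-algebra $A$ over $\K$ is isomorphic to a hereditary subalgebra of $\Cs(G)$ for a finitely generated Kazhdan group $G$.
If $A$ is unital, this subalgebra is a corner.
\end{theorem}
\begin{proof}
By Lemma~\ref{ring} and Theorem~\ref{corner}, $\tilde A$ is isomorphic to a corner of $\Cs(G)$.
An ideal of a corner is hereditary, and a unital hereditary subalgebra is a corner.
\end{proof}

A hereditary subalgebra of a separable complex C*-algebra is stably isomorphic to the ideal it generates~\cite{Bro}, and has the same spectrum as that ideal.
So we have the following.

\begin{corollary}
Every separable complex C*-algebra is stably isomorphic to an ideal of $\Cs(G)$ for a finitely generated Kazhdan group $G$.
In particular, every second countable locally compact Hausdorff space is homeomorphic to an open subset of the unitary dual of such a group.
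\end{corollary}

\section{C.e.\ presentations and hyperbolic groups}\label{sec5}

We use two theorems from combinatorial group theory.

\begin{fact}[Higman~\cite{Hig}]
There is a finitely presented group $W$ which contains every finitely generated recursively presented group.
\end{fact}

\begin{fact}[Ollivier--Wise~\cite{OW}]
Every finitely presented group is the quotient of a torsion-free hyperbolic group by a normal Kazhdan subgroup.
\end{fact}

Fix a torsion-free hyperbolic group $\Lambda$ and a normal Kazhdan subgroup $N$ with $\Lambda/N\cong W$.

\begin{theorem}\label{higman}
Let $A^\dagger$ be a presentation of a C*-algebra over $\K$.
The following are equivalent:
\begin{enumerate}[label=(\alph*)]
\item $A^\dagger$ is c.e.,
\item $A^\dagger$ embeds computably, with hereditary image, into $\Cs(G)$ for a finitely generated recursively presented Kazhdan group $G$,
\item $A^\dagger$ embeds computably into $\Cs(\Lambda)$.
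\end{enumerate}
\end{theorem}
\begin{proof}
(a) $\implies$ (b).
Take a c.e.\ algebra $R$ from Lemma~\ref{ring}.
Then $G$ is recursively presented by Proposition~\ref{group}.
Given a rational point $r$ of $A^\dagger$, regarded as an element of $R$, search for an integer $k$ and $g\in\mc U$ with $r=kg_{00}$.
Then search for an expression of $g$ as a word in the finitely many generators of $G$.
Both searches end, since the relations of $R$ and $G$ are c.e.
Now $\rho(r)=k\,zgz$, and $z$ is computable.

(b) $\implies$ (c).
An embedding of $G$ into $W$ induces a computable embedding of $\Cs(G)$ into $\Cs(W)$.
The projection $p_N\in\Cs(\Lambda)$ is central because $N$ is normal, and it is computable by Fact~\ref{kazhdan}.
The representations of $p_N\Cs(\Lambda)$ are exactly the representations of $\Lambda$ which are trivial on $N$.
So $\lambda N\mapsto\lambda p_N$ is a computable isomorphism from $\Cs(W)$ onto $p_N\Cs(\Lambda)$.

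(c) $\implies$ (a).
By Fact~\ref{rightce}, the norms of rational points of $\Cs(\Lambda)$ are uniformly approximable from above.
A computable embedding transfers this to $A^\dagger$, and we apply Fact~\ref{rightce} again.
\end{proof}

\begin{corollary}
Over $\mathbb C$, the algebra $\Cs(\Lambda)$ contains every separable exact C*-algebra, and every separable C*-algebra embeds into an ultrapower of it.
\end{corollary}
\begin{proof}
The Cuntz algebra $\mc O_2$ has a c.e.\ presentation, and it contains every separable exact C*-algebra~\cite{KP}.
Any separable $A$ is the inductive limit of the algebras $A_n$ given by finite parts of one of its presentations.
So $A$ embeds into an ultraproduct of the $A_n$, and each $A_n$ embeds into $\Cs(\Lambda)$.
\end{proof}

We now determine how hard it is to present $\Cs(\Lambda)$.
The use of property (T) to separate matrix norms on a fixed generating set is borrowed from Junge and Pisier~\cite{JP}.

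\begin{theorem}\label{degree}
For a set $Z\subseteq\N$, the following are equivalent:
\begin{enumerate}[label=(\alph*)]
\item $Z$ computes the halting problem $\emptyset'$,
\item $\Cs(\Lambda)$ has a $Z$-computable presentation,
\item $\Cs(\Lambda)$ embeds into a C*-algebra with a $Z$-computable presentation.
\end{enumerate}
\end{theorem}
\begin{proof}
(a) $\implies$ (b) follows from Fact~\ref{rightce}, and (b) $\implies$ (c) is clear.

(c) $\implies$ (a).
Let $S$ and $\varepsilon$ be as in Fact~\ref{kazhdan} for $\mathrm{SL}_3(\Z)$, with $\varepsilon<1$ dyadic.
Let $\lambda_n$ be the permutation representation of $\mathrm{SL}_3(\Z)$ on the projective plane over the $n$-th finite prime field.
Let $f_n$ be the projection onto the orthogonal complement of the constants.
The actions are $2$-transitive, so the representations $\sigma_n=f_n\lambda_n$ are absolutely irreducible.
They have distinct dimensions.
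Put
\[m_n=|S|^{-1}\sum_{s\in S}f_n\lambda_n(s)\otimes s,\]
a self-adjoint matrix over the rational group algebra.
In any representation of $\mathrm{SL}_3(\Z)$, the norm of $m_n$ is $1$ if the representation contains $\sigma_n$, and is at most $1-\varepsilon$ otherwise.

Let $A$ be the quotient of $\Cs(\mathrm{SL}_3(\Z))$ by the relations which say that each entry of $m_n^l$ has norm at most $(1-\varepsilon)^l$, for $n\in\emptyset'$ and $l\ge1$.
This presentation is c.e.
If $n\in\emptyset'$, then $\norm{m_n}\le1-\varepsilon$ over $A$.
If $n\notin\emptyset'$, then $\sigma_n$ factors through $A$, so $\norm{m_n}=1$.

By Theorem~\ref{higman} and (c), $A$ embeds into an algebra $B$ with a $Z$-computable presentation.
Replace each of the finitely many $s\in S$ by a rational point of $B$ within $\varepsilon/3$ of it.
This changes every $\norm{m_n}$ by at most $\varepsilon/3$.
For $x\in M_k(B)$ we have
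\[\max_{i,j}\norm{x_{ij}}\le\norm x\le k\max_{i,j}\norm{x_{ij}}.\]
Applying this to high powers of $x^*x$ shows that the norms of matrices of rational points are uniformly $Z$-computable.
Thus $Z$ decides whether $n\in\emptyset'$.
\end{proof}

Finally, we turn to word problems.
Let $(A,\overline a)$ be a presentation by contractions.
Its \textbf{word problem} is the kernel of the map onto $A$ from the universal C*-algebra on the same number of contractions; the standard presentation of the latter algebra is computable~\cite{Fox}.
The word problem is \textbf{computable closed} if the open rational balls which meet it are c.e., and its complement is a c.e.\ union of open rational balls.
Fox asked whether a noncomputable presentation can have a computable closed word problem~\cite[Question 3.13]{Fox}.
Functional calculus shows that it cannot.

\begin{proposition}
A presentation with a computable closed word problem is computable.
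\end{proposition}
\begin{proof}
The open ball with center $r$ and radius $d$ meets the word problem exactly when $\norm{r(\overline a)}<d$.
So this condition is c.e.
On the other hand, $(r^*r-d^2)_+$ is a computable point, uniformly in $r$ and $d$, by polynomial approximation.
It lies outside the word problem exactly when $\norm{r(\overline a)}>d$.
Membership of a computable point in a c.e.\ union of open rational balls is c.e., so this condition is c.e.\ too.
\end{proof}

Fox also asked for a group with solvable word problem whose universal or reduced C*-algebra does not have a computable closed word problem~\cite[Question 3.21]{Fox}.
By the proposition, the standard presentations in~\cite{GS} and~\cite{Gol} already give examples.
Since hyperbolic groups have solvable word problem, Theorem~\ref{degree} gives an example for which no choice of generators helps.

\begin{corollary}
The group $\Lambda$ has solvable word problem, but no presentation of $\Cs(\Lambda)$ has a computable closed word problem.
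\end{corollary}

In Theorem~\ref{higman}, the image is hereditary only before we pass to a finitely presented group.
We do not know whether this loss is necessary.

\begin{question}
Is every unital C*-algebra with a c.e.\ presentation a corner of $\Cs(G)$ for a finitely presented group $G$?
\end{question}

\end{document}
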